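# Plus-pure thresholds are rational, and equal log canonical thresholds for large $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a complete normal local domain of mixed characteristic with perfect residue field. We prove that the jumping numbers of the $+$-test ideals and BCM test ideals $\tau_B(R,\Delta+t\operatorname{div}f)$ are rational and discrete. In particular, plus-pure thresholds are rational. We also prove that on a scheme of finite type over $\mathbb Z$, for all but finitely many $p$, these test ideals equal the multiplier ideals for all $t$ simultaneously. Hence the plus-pure threshold of an integer polynomial equals its log canonical threshold for all large $p$.

## 1. Introduction

Let $(R,\mathfrak m)$ be a complete Noetherian local domain of mixed characteristic $(0,p)$ and dimension $n+1$, with perfect residue field. Let $B$ be a perfectoid balanced big Cohen–Macaulay (BCM) $R^+$-algebra, for example the $p$-adic completion $\widehat{R^+}$. Fix $0\ne f\in\mathfrak m$ and compatible rational powers of $p$ and $f$ in $R^+$. Put
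$$\mathbb E=H^{n+1}_{\mathfrak m}(B),\qquad c(\xi)=\inf\{t\in\mathbb Q_{\ge0}: f^t\xi=0\}\quad(\xi\in\mathbb E).$$

Suppose $R$ is normal, $K_R$ and $\Delta$ are effective, and $m(K_R+\Delta)=\operatorname{div}h$. The test ideal of Ma–Schwede [MS] is
$$\tau_B(R,\Delta+t\operatorname{div}f)=\operatorname{Ann}_{\omega_R}\ker\big(h^{1/m}f^t:H^{n+1}_{\mathfrak m}(R)\to\mathbb E\big).\tag{1}$$
For $B=\widehat{R^+}$ this is the $+$-test ideal $\tau_+$. The plus-pure threshold $\operatorname{ppt}(f)$ of [CPQST] is the supremum of the $t$ for which $f^t:R\to R^+$ is pure.

### Previous results

*Rationality.* In characteristic $p$, discreteness and rationality of jumping numbers were proved in [BMS, KLZ, BSTZ]. Hacon, Lamarche and Schwede conjectured the same for $\tau_+$ [HLS, Conjecture 8.4]. The characteristic $p$ proofs use that $p$ times a jumping number is a jumping number. This is false in mixed characteristic [BJPRSS].

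Rationality was known in special cases. Yoshikawa [Y1] proved it for the perfectoid pure threshold of the element $p$ in a regular ring. Takamatsu and Yoshikawa [TY] proved it for the same threshold on lifts of rational double points. There are also explicit computations [CPQST, BJPRSS, Yam]. Even for $2^3+x^3+y^3\in\mathbb Z_2[[x,y]]$, these only place the threshold in $[2/3,3/4]$.

*Large primes.* For an integer polynomial one has $\operatorname{fpt}\le\operatorname{ppt}\le\operatorname{lct}$ (see [BJPRSS]), so $\operatorname{ppt}\to\operatorname{lct}$ as $p\to\infty$. Yamaguchi [Yam] proved equality for $x^a+y^b$ and certain other diagonal polynomials. Yoshikawa [Y2] proved that cones over smooth Calabi–Yau hypersurfaces are perfectoid pure if $p$ exceeds the dimension and does not divide the degree.

### New results

**Theorem A.** *There is an integer $N\ge1$ such that $c(\eta)\in\frac1N\mathbb Z$ for every $\eta\in H^{n+1}_{\mathfrak m}(R)$. Consequently:*

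1. *If $R$ is normal and $K_R+\Delta$ is $\mathbb Q$-Cartier, the jumping numbers of $t\mapsto\tau_B(R,\Delta+t\operatorname{div}f)$ are rational and have no accumulation point.*
2. *If $R$ is $\mathbb Q$-Gorenstein and $+$-regular, for example regular, then $\operatorname{ppt}(f)\in\mathbb Q$.*

This proves [HLS, Conjecture 8.4] for $\mathbb Q$-Cartier divisors on $\operatorname{Spec}R$, with $R$ as above, normal and $\mathbb Q$-Gorenstein. There is no restriction on $p$ or on ramification, and neither $R$ nor $f$ need be algebraic. We do not treat non-principal ideals or imperfect residue fields.

**Theorem B.** *Let $X$ be a normal integral affine scheme, flat and of finite type over $\mathbb Z$. Let $\Delta\ge0$ with $K_X+\Delta$ $\mathbb Q$-Cartier, and let $0\neq f\in\mathcal O(X)$. For all but finitely many primes $p$,*
$$\tau_B(\widehat{\mathcal O}_{X,x},\Delta+t\operatorname{div}f)=\mathcal J(X,\Delta+t\operatorname{div}f)\,\widehat{\mathcal O}_{X,x}$$
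*for every closed point $x$ of characteristic $p$, every $B$, and every rational $t\ge0$. Here $\mathcal J$ is computed on a log resolution of $X_{\mathbb Q}$, spread out over an open subset of $\operatorname{Spec}\mathbb Z$.*

Theorem 6.1 gives an effective version.

**Corollary C.** *Let $0\ne f\in\mathbb Z[x_1,\dots,x_n]$ with $f(0)=0$. For all but finitely many $p$,*
$$\operatorname{ppt}\big(f\in\mathbb Z_p[[x_1,\dots,x_n]]\big)=\operatorname{lct}_0(f).$$
*If $\operatorname{lct}_0(f)=1$, then $\mathbb Z_p[[x]]/(f)$ is perfectoid pure for all but finitely many $p$.*

For $F$-pure thresholds this equality can fail for infinitely many $p$, as it does for $x^2+y^3$.

### Method

We construct submodules $D_{a,t}\subset\mathbb E$ from the Kummer étale cohomology of a log resolution of $R[1/p]$. Unlike the image of $H^{n+1}_{\mathfrak m}(R)$, this family is stable under a partially defined Frobenius. It also satisfies a uniform finiteness property, up to small powers of $p$. We obtain a set of real numbers that contains the jumping numbers and is stable under multiplication by $p$. We then adapt the arguments of [BMS, KLZ].

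Section 3 builds on the Galois cohomology computations of Tate, Faltings and Scholze, and on a retraction in the style of Kiehl and Elkik. Section 4 is modelled on [CLMST, Lemma 5.1.6] and on the principle of [BMPSTWW] that perturbing by $p$ suffices. Section 6 uses Akizuki–Nakano vanishing as Hara did in characteristic $p$ [Ha].

## 2. Set-up

### 2.1. Quoted results

**(Q1)** The ring $\widehat{R^+}$ is a perfectoid BCM algebra. If $Y\to\operatorname{Spec}R$ is an alteration, then $R\Gamma(Y^+,\mathcal O/p)=R^+/p$ [Bh, Corollary 5.17 and Theorem 3.1].

**(Q2)** Any set of perfectoid BCM $R^+$-algebras maps $R^+$-linearly to a single one [MS, Theorem 4.9].

**(Q3)** An integral algebra $S$ over a perfectoid ring has a universal perfectoid algebra $S_{\rm perfd}$, compatible with perfectoid base change. If $S\to S'$ is integral and $S[1/g]=S'[1/g]$, the cone of $S_{\rm perfd}\to S'_{\rm perfd}$ is a complex of $(S/g)_{\rm perfd}$-modules [BS, §8.2, Corollary 8.12, Theorem 10.11].

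**(Q4)** Let $\varprojlim\operatorname{Spa}(Q_m[1/p],Q_m)$ be a log affinoid perfectoid object over a locally noetherian fs log adic space over $\mathbb Q_p$. Its cohomology with coefficients in $\mathcal O^+/p$ is almost $\varinjlim Q_m/p$, placed in degree $0$ [DLLZ, Theorem 5.4.3].

**(Q5)** A rational subset of an affinoid perfectoid space $\operatorname{Spa}(P[1/p],P)$ is affinoid perfectoid. It is defined by finitely many inequalities $|\alpha_i|\le|\alpha|$, where $\alpha_i,\alpha\in P$ have compatible $p$-power roots and $\alpha_0$ is a unit times a power of $p$. Its ring $\mathcal O^+$ is almost the closure of $P[(\alpha_i/\alpha)^{1/p^\infty}]$ [S1, 6.3, 6.4, 6.7].

**(Q6)** (Hartshorne–Speiser–Lyubeznik.) A locally nilpotent $p^e$-linear endomorphism of an Artinian module over a complete $F$-finite local ring of characteristic $p$ is nilpotent [Ly, Proposition 4.4]. See [BB] for the Matlis dual statement for all $e$.

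### 2.2. Systems

Exponents $a,b,\delta$ of $p$ lie in $\mathbb Z[1/p]$, and $\delta>0$. A *system* is a family $(M_a)$ of modules over a Noetherian ring, with compatible maps $M_a\to M_b$ for $a\le b$. We use the same terms for quasi-coherent sheaves.

- A system is *$\delta$-small* if all maps $M_a\to M_{a+\delta}$ vanish.
- It is *$\delta$-finite* if all these maps have finitely generated image.
- It is *tame* if it is $\delta$-finite for every $\delta$.
- A map of systems is a *$\delta$-isomorphism* if its kernel and cokernel are $\delta$-small.

Smallness and finiteness pass to subquotients, and the parameters $\delta$ add in extensions. The same holds with "Artinian image" in place of "finitely generated image". Thus a first quadrant spectral sequence multiplies $\delta$ by a constant depending only on the cohomological degree. We write $O(\delta)$ for such multiples.

### 2.3. The cohomology groups

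In Sections 2–4, $R$ is normal and $f$ is any nonzero element. Choose a finite inclusion $A=W[[x_1,\dots,x_n]]\subset R$, where $W$ is the Witt ring of a perfect field. Choose $0\ne g\in A$, divisible by $pf$ in $R$, such that $R[1/g]$ is étale over $A[1/g]$. Fix compatible roots of $g$.

By resolution for excellent $\mathbb Q$-schemes [Te], there is a projective birational map $Y\to\operatorname{Spec}R$ with the following properties. The scheme $Y$ is normal, and the map is an isomorphism over $R[1/g]$. The scheme $Y[1/p]$ is regular, and $Z=V(g)_{\rm red}\subset Y[1/p]$ has simple normal crossings.

Let $\mathcal Y$ be the adic generic fibre of the $p$-adic completion of $Y$, with the log structure given by $Z$. Cohomology of log adic spaces is always Kummer étale cohomology.

For $u=(a,t,s)\in\mathbb Z[1/p]\times\mathbb Q^2$ define
$$\mathcal F_u=p^{-a}f^{-t}g^{-s}\mathcal O^+\subset\mathcal O[1/g].$$
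The roots exist Kummer étale locally and are unique up to roots of unity. So $\mathcal F_u$ is an invertible $\mathcal O^+$-module, increasing in $u$. Put
$$E_u=H^{n+1}_{\mathfrak m}R\Gamma(\mathcal Y,\mathcal F_u),\qquad H_u=H^{n}_{\mathfrak m}R\Gamma(\mathcal Y,\mathcal F_u/p).$$
We omit $s$ when it is $0$. The boundary map $H_u\to E_u[p]$ is surjective.

**Lemma 2.1.** *Let $Y'$ range over the normal projective alterations of $Y$, with function field inside $\operatorname{Frac}R^+$, such that $Y'[1/p]$ is regular and $V(g)$ has simple normal crossings there. Then $R^+/p\simeq\varinjlim R\Gamma(\mathcal Y',\mathcal O^+/p)$.*

*Proof.* These $Y'$ are cofinal among all alterations, by [Te]. A quasi-compact Kummer étale map becomes étale after extracting enough roots of local equations of the boundary [DLLZ, §4.2]. So in the colimit we may use étale cohomology.

At a point of $\varprojlim|\mathcal Y'|$, the colimit of the residue fields is henselian. It has a dense algebraically closed subfield, the residue field of the underlying point of $\varprojlim Y'$. By Krasner's lemma it is algebraically closed. Hence étale covers split locally in the limit, and we may use the analytic topology.

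Finally, $(|\mathcal Y'|,\mathcal O^+/p)$ is the limit of the reductions mod $p$ of the admissible blow-ups of $Y'$. So the colimit equals $\varinjlim R\Gamma(Y',\mathcal O/p)$, which is $R^+/p$ by (Q1). ∎

On a large $Y'$, multiplication by $p^af^tg^s$ identifies $\mathcal F_u$ with $\mathcal O^+$. Lemma 2.1 and the map $R^+\to B$ therefore give compatible $R$-linear maps
$$\iota:E_u\to\mathbb E,\qquad \iota:H_u\to H^n_{\mathfrak m}(B/p)=\mathbb E[p].$$
The transition map from $u$ to $u+(a,t,s)$ corresponds to multiplication by $p^af^tg^s$ on $\mathbb E$.

## 3. Uniform finiteness

**Proposition 3.1.** *Let $\delta>0$.*

*(a) The image of $H_{a,t}\to H_{a+\delta,t}$ is an Artinian $R$-module.*

*(b) There is $M\ge1$ such that $H_{\bullet,t}\to H_{\bullet,t'}$ is a $\delta$-isomorphism whenever $t\le t'$ and $\lfloor Mt\rfloor=\lfloor Mt'\rfloor$.*

*(c) For fixed $t$, the map $H_{\bullet,t,0}\to H_{\bullet,t,s}$ is a $\delta$-isomorphism for all small $s>0$.*

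### 3.1. Charts

A *chart* is a normal, $p$-torsion-free, finitely generated $A$-algebra $S$, together with an integer $l$ and a presentation
$$S[1/p]=A[1/p][T_1,\dots,T_N]/(\phi_1,\dots,\phi_r).$$
We require some $r\times r$ minor of the Jacobian of $\phi$, in the variables $x_1,\dots,x_n,T_{l+1},\dots,T_N$, to be a unit of $S[1/p]$. Let $\mathcal V_S$ be the generic fibre of $\widehat S$, with the log structure given by $T_1,\dots,T_l$.

Any étale algebra has a presentation with invertible square Jacobian. So a normal finitely generated model of an étale $S[1/p]$-algebra is again a chart.

The scheme $Y[1/p]$ is covered by affine opens $U_i$ having such a presentation, with $Z=V(T_1\cdots T_l)$. Indeed, let $\mathfrak n$ be a maximal ideal of the regular ring $A[1/p][T]$. Its residue field $\kappa$ is finite over $W[1/p]$. The partial derivatives give a map $\mathfrak n/\mathfrak n^2\to\kappa^{n+N}$. It is surjective, as one sees from the minimal polynomials of the coordinates, and hence bijective. So the usual Jacobian criterion applies. After shrinking, we may assume that on each $U_i$
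$$f=wT^\mu,\qquad g=w'T^{\mu'},\qquad \mu,\mu'\in\mathbb N^l,\quad w,w'\in\mathcal O(U_i)^\times.\tag{2}$$

Choose ideal sheaves $\mathcal I_i$ on $Y$ cutting out the complement of $U_i$ in $Y[1/p]$. Replace $Y$ by the normalized blow-up of $\sum\mathcal I_i$. This changes neither $Y[1/p]$ nor $\mathcal Y$. Now $Y$ has a finite affine cover whose members and their intersections are charts satisfying (2).

**Lemma 3.2.** *Let $S$ be a chart and $P=A\langle T_1,\dots,T_N\rangle$. After an affine change of each $T_j$, there is a rational subset $\mathcal W\subset\operatorname{Spa}(P[1/p],P)$ on which $T_{l+1},\dots,T_N$ are units of $\mathcal O^+$, such that the natural map $\mathcal V_S\to\mathcal W$ has a retraction preserving $T_1,\dots,T_l$.*

*Proof.* Rescale $T_j$ for $j\le l$, and replace $T_j$ by $1+p^kT_j$ with $k\gg0$ for $j>l$. We may then assume $T_j\in S$ for all $j$, $T_j\in1+pS$ for $j>l$, and $\phi_i\in A[T]$. Let $h_i\in A[1/p][T]$ represent algebra generators of $S$, including the elements $(T_j-1)/p$ for $j>l$. Put
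$$\mathcal W=\{|h_i|\le1,\ |\phi_i|\le|p|^e\},\qquad Q=\mathcal O^+(\mathcal W).$$
The chosen minor divides some $p^k$ in $A[T]/(\phi)$. So it divides $p^k$ in $Q$ when $e>k$.

Write $z=(x,T)$. For $v\in(pQ)^{n+N}$, Taylor's formula defines a ring homomorphism $A[T]\to Q$, $\psi\mapsto\psi(z+v)$. If $e>2k$, Newton's method gives $v\in(p^{e-k}Q)^{n+N}$ with $\phi(z+v)=0$. This $v$ is supported in the $r$ chosen variables and vanishes on $\mathcal V_S$. For $e\gg0$ we also have $h_i(z+v)\in Q$. The resulting homomorphism $S\to Q$ defines the retraction. ∎

### 3.2. The local computation

For $\theta\in\mathbb Q^l$ put $\mathcal G_{a,\theta}=(p^{-a}T^{-\theta}\mathcal O^+)/p$.

**Lemma 3.3.** *Fix a chart $S$ and a degree $j$.*

*(a) For each $\theta$, the system $H^j(\mathcal V_S,\mathcal G_{\bullet,\theta})$ is tame over $S$.*

*(b) For each $\delta$ there is $M$ such that $H^j(\mathcal V_S,\mathcal G_{\bullet,\theta})\to H^j(\mathcal V_S,\mathcal G_{\bullet,\theta'})$ is a $\delta$-isomorphism whenever $\theta\le\theta'$ and $\lfloor M\theta\rfloor=\lfloor M\theta'\rfloor$.*

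*Proof.* Restriction from $\mathcal W$ to $\mathcal V_S$ is linear over $Q\to\widehat S$. By Lemma 3.2 it has an additive section compatible with all transition maps. So it suffices to prove the lemma for $\mathcal W$, with tameness over $Q$. Assume $\delta<1$.

*Step 1: the tower.* Put $y=(1+x_1,\dots,1+x_n,T_1,\dots,T_N)$. Let $\mathbb O_m=\mathbb Z_p\otimes_{\mathbb Z}\mathbb Z[\zeta_m]$ and $\mathbb O=\bigcup\mathbb O_m$. In $\mathbb O[1/p]$, the symbol $p^a$ denotes an element of $\mathbb Q_p(\zeta_{p^\infty})$ of valuation $a$.

Let $P_m=(P\otimes_{\mathbb Z_p}\mathbb O_m)[y^{1/m}]$, with the roots adjoined formally. Let $\mathcal W_m\to\mathcal W$ be the corresponding Kummer étale cover, and let $Q_m=\mathcal O^+(\mathcal W_m)$. By excellence, $Q$ is Noetherian and $Q_m$ is finite over $Q$. Write $P_\infty,Q_\infty$ for the unions, and let
$$\Gamma=\widehat{\mathbb Z}(1)^{n+N}\rtimes\widehat{\mathbb Z}^\times$$
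be the Galois group of the tower.

The ring $\widehat P_\infty$ is perfectoid, so the tower is log affinoid perfectoid. By (Q4) and the Cartan–Leray spectral sequence, we may replace our system by $H^j(\Gamma,p^{-a}T^{-\theta}Q_\infty/p)$, up to a $\delta$-isomorphism.

*Step 2: descent to finite level* (compare [S2, Lemma 4.5]). Put $Q'_m=Q_m\otimes_{P_m}P_\infty$. Then $\widehat{Q'_m}\subset\widehat Q_\infty$ are open bounded subrings of the same rational localization of $\widehat P_\infty[1/p]$.

Use (Q5), and round the exponents of the $\alpha_i/\alpha$ down to $p^{-k}\mathbb Z$. For $k\gg0$ this shows that $p^\delta\widehat Q_\infty$ lies in the closure of $\widehat P_\infty[(\alpha_i/\alpha)^{1/p^k}]$. These finitely many generators lie in $Q_m+p\widehat Q_\infty$ for a suitable $m$. Hence
$$p^\delta\widehat Q_\infty\subset\widehat{Q'_m}+p\widehat Q_\infty.$$
Iterating and using boundedness gives $p^\delta\widehat Q_\infty\subset\widehat{Q'_m}$. So we may replace $Q_\infty$ by $Q'_m$, up to an $O(\delta)$-isomorphism. The integer $m$ does not depend on $\theta$.

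*Step 3: the geometric directions.* Extend $\theta$ by zero to all coordinates of $y$. Then
$$p^{-a}T^{-\theta}Q'_m/p=\bigoplus_\beta\,(y^\beta Q_m/p)\otimes_{\mathbb O_m}p^{-a}\mathbb O,$$
where $\beta\in\mathbb Q^{n+N}$ satisfies $-\theta_i\le\beta_i<-\theta_i+1/m$. The abelian normal subgroup $m\widehat{\mathbb Z}(1)^{n+N}$ acts on the $\beta$-summand through a character $\chi_\beta$. Its cohomology there is killed by every $\chi_\beta(\gamma)-1$.

Take $M=mp^k$ with $k\ge2$ and $p^{-k}\le\delta$. If $M\beta$ is not integral, the order of $\chi_\beta$ does not divide $p^k$. Then some $\chi_\beta(\gamma)-1$ divides $p^\delta$. Up to an $O(\delta)$-isomorphism, we may therefore keep only the summands with $M\beta$ integral. They form the $\Gamma$-stable submodule
$$U_a=L\otimes_{\mathbb O_M}p^{-a}\mathbb O,\qquad L=T^{-\lfloor M\theta\rfloor/M}(Q_m\otimes_{P_m}P_M)/p.$$
This depends only on $\lfloor M\theta\rfloor$, which proves (b). Since $\delta$ is arbitrary, (a) follows once we show that $H^j(\Gamma,U_\bullet)$ is tame.

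*Step 4: the arithmetic direction.* By Hochschild–Serre we may replace $\Gamma$ by the Galois group of the tower over $\mathcal W_M$. This group acts trivially on the finite $Q$-module $L$. Its geometric part acts trivially on $U_a$, and the cohomology of that part is a finite sum of copies of $U_a$. Galois descent removes the roots of unity of order prime to $p$.

Put $O_i=\mathbb Z_p[\zeta_{p^i}]$ and $\varpi_i=\zeta_{p^i}-1$. Let $p^e$ exactly divide $M$, and let $\gamma$ be the automorphism $\zeta\mapsto\zeta^{1+p^e}$. It remains to treat the two-term complex given by $\gamma-1$ on $L\otimes_{O_e}p^{-a}O_\infty$.

Fix $a<b$, and choose $i_0\ge e$ with $p^a,p^b\in O_{i_0}[1/p]$. There is a $\gamma$-stable decomposition
$$O_\infty=O_{i_0}\oplus\bigoplus_{i>i_0,\ 0<k<p}X_{i,k},\qquad X_{i,k}=O_{i-1}\zeta_{p^i}^k.$$
For $i\gg0$, $\gamma$ acts trivially on $p^{-b}O_{i-1}$ modulo $\varpi_{i-1-e}$. It multiplies $\zeta_{p^i}^k$ by $\zeta_{p^{i-e}}^k$, and $\varpi_{i-e}$ has smaller valuation than $\varpi_{i-1-e}$. Hence $\gamma-1$ is injective on $p^{-b}X_{i,k}$, with image $\varpi_{i-e}\,p^{-b}X_{i,k}$.

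For $i\gg0$ this image contains $p^{-a}X_{i,k}$. Then $(\gamma-1)^{-1}$ is an $O_e$-linear null-homotopy of the transition map on this summand. Only finitely many summands remain, so the transition map on cohomology has finitely generated image. ∎

### 3.3. Proof of Proposition 3.1

Let $S$ be a member of our cover of $Y$, or an intersection of members. For $k\ge1$, let $S_k$ be the normalization of $S$ in the finite étale Galois $S[1/p]$-algebra obtained by formally adjoining $\zeta_k$ and $w^{1/k}$. It is a chart.

(a) Choose $k$ with $kt\in\mathbb Z$. On $\mathcal V_{S_k}$, multiplication by $w^t$ identifies $\mathcal F_{a,t}/p$ with $\mathcal G_{a,t\mu}$. By Lemma 3.3(a) and Hochschild–Serre, $H^j(\mathcal V_S,\mathcal F_{\bullet,t}/p)$ is tame over $S$.

Let $\nu$ be the specialization map from $\mathcal Y_{\text{két}}$ to $Y\otimes\mathbb F_p$. The sheaves $R^j\nu_*(\mathcal F_u/p)$ are quasi-coherent. Indeed, for $h\in S$, the derived direct image of $\mathcal O^+/p$ from $\{|h|=1\}$ to $\mathcal V_S$ is $(\mathcal O^+/p)[1/h]$. This is checked on geometric stalks, which are valuation rings modulo $p$. Cohomology commutes with filtered colimits, so it commutes with inverting $h$.

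Thus $R^j\nu_*(\mathcal F_{\bullet,t}/p)$ is tame. Since $Y$ is proper over $R$, the system $H^j(\mathcal Y,\mathcal F_{\bullet,t}/p)$ is tame over $R$. Local cohomology of a finite $R$-module is Artinian, and (a) follows.

(b), (c) Choose $k$ so large that $|w^{\epsilon}w'^{\epsilon'}|$ lies between $|p|^\delta$ and $|p|^{-\delta}$ for $0\le\epsilon,\epsilon'<1/k$. Let $t\in[i/k,(i+1)/k)$ and $s\in[0,1/k)$, and put $\theta=t\mu+s\mu'$. On $\mathcal V_{S_k}$ we have
$$p^{-a+\delta}T^{-\theta}\mathcal O^+\subset w^{i/k}\mathcal F_{a,t,s}\subset p^{-a-\delta}T^{-\theta}\mathcal O^+.$$
So on this range of $(t,s)$ we may replace $\mathcal F_{\bullet,t,s}/p$ by $\mathcal G_{\bullet,\theta}$, up to $O(\delta)$-isomorphisms.

Let $M_0$ be as in Lemma 3.3(b), for all the finitely many $S_k$ and all degrees up to $n+2$. For (b), take $M$ divisible by $k$ and by all nonzero $M_0\mu_j$. Then $\lfloor Mt\rfloor$ determines $i$ and $\lfloor M_0t\mu\rfloor$. For (c), note that $\lfloor M_0(t\mu+s\mu')\rfloor=\lfloor M_0t\mu\rfloor$ for small $s>0$.

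In both cases the Hochschild–Serre, Čech and local cohomology spectral sequences give an $O(\delta)$-isomorphism. Since $\delta$ is arbitrary, we are done. ∎

## 4. Almost injectivity

**Proposition 4.1.** *If $\xi\in H_{a,t}$ and $\iota(\xi)=0$, then $\xi$ maps to zero in $H_{a+\delta,t}$ for every $\delta>0$. The same holds with $E$ in place of $H$.*

*Proof.* In this proof, "almost zero" means killed by $g^\epsilon$ for all rational $\epsilon>0$.

Let $R_m\subset R^+$ be the normalization of $R[\zeta_m,f^{1/m},g^{1/m},(1+x_i)^{1/m}]$. Let $\widetilde R=\bigcup R_m$, with Galois group $G$ over $R$. The ring $\widetilde R$ contains
$$A_\infty=\bigcup_jA[\zeta_{p^j},(1+x_i)^{1/p^j}],$$
a union of regular local rings whose $p$-adic completion is perfectoid. So $R_\infty=\widetilde R_{\rm perfd}$ is a perfectoid ring by (Q3).

Let $Y_m$ be the normalization of $Y$ in $\operatorname{Frac}R_m$. By Abhyankar's lemma, $\mathcal Y_m\to\mathcal Y$ is a Galois Kummer étale cover. Put $\widetilde C=\varinjlim R\Gamma(\mathcal Y_m,\mathcal O^+/p)$.

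*Step 1: the natural map $R_\infty/p\to\widetilde C$ is an almost isomorphism.* Let $\mathcal X_m=\operatorname{Spa}(R_m[1/p],R_m)$, for the $p$-adic topology. The limit of the $\mathcal X_m$, as a diamond, is the affinoid perfectoid space of $R_\infty$. By continuity of étale cohomology [S4, 14.9, 15.6] and almost acyclicity, $\varinjlim R\Gamma(\mathcal X_{m,\text{ét}},\mathcal O^+/p)$ is almost $R_\infty/p$.

The map $\rho:\mathcal Y_{m,\text{két}}\to\mathcal X_{m,\text{ét}}$ is an isomorphism over $\{g\ne0\}$. So the cone of $\mathcal O^+/p\to R\rho_*(\mathcal O^+/p)$ has cohomology sheaves supported on $\{g=0\}$. They are killed by $g^{1/m}$, since $g^{1/m}\in p\mathcal O^+$ near that set. Passing to the colimit proves the claim. By functoriality, this map is compatible with the maps of both sides to $R^+/p$.

*Step 2: $H^j_{\mathfrak m}(\widetilde C)$ is almost zero for $j<n$, and so is the kernel of $H^n_{\mathfrak m}(\widetilde C)\to H^n_{\mathfrak m}(B/p)$.* By (Q2), applied to $A$, there is a perfectoid BCM algebra $B'$ over $A^+=R^+$ receiving a $\sigma$-semilinear map from $B$ for every $\sigma\in\operatorname{Aut}(R^+/A_\infty)$. It is faithfully flat over $A_\infty$, because $A_\infty$ is a union of regular local rings finite over $A$.

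Let $\Sigma$ be the profinite set of $A_\infty$-embeddings $\widetilde R\to R^+$. The map to locally constant functions
$$\widetilde R\otimes_{A_\infty}B'\to C(\Sigma,B')$$
is integral, and it is an isomorphism after inverting $g$. By (Q3) and flatness,
$$H^j_{\mathfrak m}(R_\infty/p)\otimes_{A_\infty}B'\to C\big(\Sigma,H^j_{\mathfrak m}(B'/p)\big)$$
is an almost isomorphism. The target vanishes for $j<n$. A class in $H^n_{\mathfrak m}(R_\infty/p)$ that dies in $H^n_{\mathfrak m}(B/p)$ dies in the target, by the choice of $B'$. Faithful flatness and Step 1 now give the claim.

*Step 3: descent.* The sheaf $\mathcal F_u$ is trivial on the tower. So there are spectral sequences
$$H^i\big(G,H^j_{\mathfrak m}(\widetilde C)\big)\Rightarrow H^{i+j}_{\mathfrak m}R\Gamma(\mathcal Y,\mathcal F_u/p),$$
where the $G$-action is twisted according to $u$. Increasing $s$ by $\epsilon$ acts on the coefficients as multiplication by $g^\epsilon$. By Step 2, this kills all terms with $j<n$, and it kills the image of $\xi$ in the term $(0,n)$.

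After $n+1$ such steps, $\xi$ is zero. So $\xi$ dies in $H_{a,t,s}$ for every $s>0$. By Proposition 3.1(c), it dies in $H_{a+\delta,t}$.

Finally let $\xi\in E_{a,t}$ with $\iota(\xi)=0$ and $p^k\xi=0$. Then $p^{k-1}\xi$ lifts to an element of $\ker(H_{a,t}\to\mathbb E[p])$. So it dies in $E_{a+\delta/2,t}$, and we conclude by induction on $k$. ∎

## 5. Proof of Theorem A

For the first assertion we may replace $R$ by a finite extension inside $R^+$. So assume that $R$ is normal and contains $\pi=p^{1/p^2}$.

Since $H^n_{\mathfrak m}(B)=0$, we have $\mathbb E[p^b]=H^n_{\mathfrak m}(p^{-b}B/B)$. Since $B$ is perfectoid, the $p$-th power map $p^{-1/p}B/B\to p^{-1}B/B$ is an additive bijection. It induces a bijection
$$F:\mathbb E[p^{1/p}]\to\mathbb E[p],\qquad F(z\xi)=z^pF(\xi)\quad(z\in B).$$
In particular $c(F\xi)=p\,c(\xi)$. Also $c(f^s\xi)=\max(0,c(\xi)-s)$.

We now measure the first index in powers of $\pi$, and define
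$$D_{a,t}=\iota(E_{a/p^2,\,t})\subset\mathbb E.$$

**Lemma 5.1.** *The $R$-modules $D_{a,t}$ have the following properties.*

**(D1)** *$D_{a,t}$ depends only on $(a,t)$ modulo $\mathbb Z^2$, and $\pi^bf^sD_{a,t}\subset D_{a+b,t+s}$ for $b,s\ge0$. The module $D_{0,0}$ contains the image of $H^{n+1}_{\mathfrak m}(R)$.*

**(D2)** *$F(D_{a,t}[\pi^{2/p}])\subset D_{pa,pt}$.*

**(D3)** *$\pi^\delta(D_{a,t}[\pi^2])$ is Artinian for every $\delta>0$.*

**(D4)** *For $0<\delta\le1$ there is $M(\delta)$ such that the following holds whenever $t\le t'$ and $\lfloor M(\delta)t\rfloor=\lfloor M(\delta)t'\rfloor$. For all $a$,*
$$\pi^\delta(D_{a,t'}[\pi^2])\subset f^{t'-t}D_{a+\delta,t},$$
*and every element of $D_{a,t}$ killed by $f^{t'-t}$ is killed by $\pi^\delta$.*

*Proof.* (D1) follows from the definitions, since $\pi,f\in R$.

Write $a'=a/p^2$. Let $\xi\in D_{a,t}$ be killed by $p^b$, and lift it to $\tilde\xi\in E_{a',t}$. By Proposition 4.1, $\tilde\xi$ dies in $E_{a'+b',t}$ for every $b'>b$. So it comes from $H^n_{\mathfrak m}R\Gamma(\mathcal Y,\mathcal F_{a'+b',t}/\mathcal F_{a',t})$.

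If $\pi^{2/p}\xi=0$, we can take $b'=1/p$. The $p$-th power map is an additive, Frobenius-semilinear map of sheaves
$$\mathcal F_{a'+1/p,t}/\mathcal F_{a',t}\to\mathcal F_{pa'+1,pt}/\mathcal F_{pa',pt}.$$
It is compatible with $F$ by the naturality of Lemma 2.1. This gives (D2).

If $\pi^2\xi=0$, we can take $b'=1$. Thus $D_{a,t}[\pi^2]\subset\iota(H_{a',t})$. Now (D3) follows from Proposition 3.1(a). The inclusion in (D4) follows from the cokernel bound in Proposition 3.1(b).

For elements killed by $\pi^2$, the last assertion of (D4) follows from Proposition 4.1 and the kernel bound in Proposition 3.1(b). In general, suppose $f^{t'-t}\xi=0$ and $\pi^{j\delta}\xi=0$ with $j\ge2$. Applying the case just proved to $\pi^{(j-2)\delta}\xi$ gives $\pi^{(j-1)\delta}\xi=0$. Descending induction finishes the proof. ∎

The rest of the argument uses only (D1)–(D4). Define
$$J=\{\,t+c(\pi\xi)\ :\ t\in\mathbb Q,\ \xi\in D_{0,t}[\pi^2],\ c(\pi\xi)>0\,\}\subset\mathbb R.$$
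By (D1), $J+\mathbb Z=J$.

**Lemma 5.2.** *The set $J$ contains every positive $c(\eta)$ with $\eta\in H^{n+1}_{\mathfrak m}(R)$. Moreover $pJ\subset J$.*

*Proof.* Let $\lambda\in\{1,1/p\}$ and $a\in\lambda\mathbb Z$, and let $\xi\in D_{a,t}$ with $c(\pi^\lambda\xi)>0$. Let $j\ge1$ be maximal with $c(\pi^{j\lambda}\xi)=c(\pi^\lambda\xi)$. Choose a rational $s$ with
$$c(\pi^{(j+1)\lambda}\xi)<s<c(\pi^\lambda\xi).$$
Then $\xi'=f^s\pi^{(j-1)\lambda}\xi$ lies in $D_{a',t+s}[\pi^{2\lambda}]$ for some $a'\in\lambda\mathbb Z$, and
$$c(\pi^\lambda\xi')=c(\pi^\lambda\xi)-s>0.$$

The module $H^{n+1}_{\mathfrak m}(R)$ is $\pi$-divisible. Write $\eta=\pi\xi$ and apply the construction with $\lambda=1$. This gives $c(\eta)\in J$.

Next let $\gamma=t+c(\pi\xi)\in J$. Apply the construction to $\pi^{1-1/p}\xi$ with $\lambda=1/p$. By (D1) and (D2), $F\xi'\in D_{0,p(t+s)}[\pi^2]$. Since $\pi F\xi'=F(\pi^{1/p}\xi')$, we get $p(t+s)+c(\pi F\xi')=p\gamma$. ∎

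Let $\delta\le1/2$. Let $t$ and $r>0$ be rational, with $\lfloor M(\delta)\,\cdot\,\rfloor$ constant on $[t,t+r)$. Define the $R$-module
$$L(t,r)=\{\xi\in\pi^{1/p}D_{-1/p,\,t}\ :\ c(\xi)<r\}.$$

**Lemma 5.3.** *The module $L=L(t,r)$ is Artinian and killed by $\pi^\delta$. Moreover $J\cap(t,t+r)\subset t+c(L)$.*

*Proof.* Each element of $L$ is killed by $f^s$ for some rational $s<r$, hence by $\pi^\delta$, by (D4). So $L\subset\pi^{1/p}(D_{-1/p,t}[\pi^2])$, which is Artinian by (D3).

Let $\gamma=t'+c(\pi\xi')\in J\cap(t,t+r)$, with $\xi'\in D_{0,t'}[\pi^2]$. Multiplying $\xi'$ by $f^{t-t'}$ if $t'<t$, we may assume $t\le t'<\gamma$. Since $D_{0,t'}=D_{-1,t'}$, (D4) gives $\pi^\delta\xi'=f^{t'-t}\xi''$ with $\xi''\in D_{\delta-1,t}$. Then $\xi=\pi^{1-\delta}\xi''$ lies in $\pi^{1/p}D_{-1/p,t}$ and satisfies $f^{t'-t}\xi=\pi\xi'$. Hence $c(\xi)=\gamma-t<r$. ∎

**Lemma 5.4.** *(a) No real number is a limit of elements of $J$ strictly above it.*

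*(b) If $(q-1)t_0\in\mathbb Z$ for some $q=p^e>1$, then $t_0$ is not a limit of elements of $J$ strictly below it.*

*Proof.* (a) Take $\delta=1/p$ and $M=M(\delta)$. Apply Lemma 5.3 to each $L=L(i/M,1/M)$. The sets $\{\xi\in L:c(\xi)\le\gamma\}$ are submodules of an Artinian module. So $c(L)$ contains no infinite strictly decreasing sequence.

(b) Take $\delta=1/q$. Choose a small rational $r>0$, and put $t=t_0-r$ and $L=L(t,r)$. Since $\pi^{1/q}L=0$, we can define
$$\Phi(\xi)=f^{(q-1)r}F^e(\xi)\qquad(\xi\in L).$$

We claim that $\Phi(L)\subset L$. Write $\xi=\pi^{1/(pq)}\xi_1$ with $\xi_1\in D_{-1/(pq),\,t}$. Then $\pi^{2/q}\xi_1=0$, so (D2) applies $e$ times and gives $F^e\xi_1\in D_{-1/p,\,qt}$. Now
$$qt+(q-1)r=t+(q-1)t_0\equiv t\pmod{\mathbb Z}.$$
Hence $\Phi(\xi)=\pi^{1/p}f^{(q-1)r}F^e\xi_1$ lies in $\pi^{1/p}D_{-1/p,t}$. Moreover
$$c(\Phi\xi)=\max\{0,\ r-q(r-c(\xi))\}<r.\tag{3}$$
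This proves the claim.

By (3), for each $\xi\in L$ we have $c(\Phi^k\xi)=0$ when $k$ is large, and then $\Phi^{k+1}\xi=0$. So $\Phi$ is a locally nilpotent $q$-linear endomorphism of the Artinian $R/\pi$-module $L$. By (Q6), $\Phi^k=0$ for a single $k$. Then (3) gives $c(\xi)\le r-r/q^k$ for all $\xi\in L$. By Lemma 5.3, $J$ misses the interval $(t_0-r/q^k,t_0)$. ∎

**Conclusion of the proof.** Let $J'\subset\mathbb R/\mathbb Z$ be the set of accumulation points of $J/\mathbb Z$. It is compact, and $pJ'\subset J'$ by Lemma 5.2. By Lemma 5.4(a), each point of $J'$ is the left endpoint of an open interval missing $J'$. So $J'$ is countable.

Suppose $J'\neq\emptyset$. Choose a minimal nonempty closed subset $\Omega\subset J'$ with $p\Omega\subset\Omega$. Being countable and compact, $\Omega$ has an isolated point $t_0$. By minimality, $\{p^et_0:e\ge1\}$ is dense in $\Omega$, so it contains $t_0$. Thus $(p^e-1)t_0\in\mathbb Z$ for some $e\ge1$. By Lemma 5.4, $t_0\notin J'$, a contradiction.

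Hence $J/\mathbb Z$ is finite. It is stable under multiplication by $p$, so its elements are rational. By Lemma 5.2 this proves the first assertion of Theorem A.

For (1), apply that assertion to $R[h^{1/m}]$. The kernel in formula (1) is then constant on each interval $(i/N,(i+1)/N)$.

For (2), take $\Delta=0$ and $B=\widehat{R^+}$. The injective hull of the residue field is $H^{n+1}_{\mathfrak m}(\omega_R)$, and its tensor product with $R^+$ is $H^{n+1}_{\mathfrak m}(h^{-1/m}R^+)$. So $\operatorname{ppt}(f)=c(h^{1/m}\eta)$, where $\eta\in H^{n+1}_{\mathfrak m}(R)$ lifts a socle generator. This number is rational. ∎

## 6. Large primes

**Theorem 6.1.** *Let $W=W(k)$ with $k$ perfect of characteristic $p>n+1$. Let $X$ be a normal scheme, finite over $\mathbb A^n_W$ with every component dominant, and étale outside $V(g_0)$ for some $0\ne g_0\in W[x]$. Let $Y_0\to X$ be a blow-up with centre supported in $V(g_0)$. Assume that $Y_0$ is smooth over $W$, and that the reduced preimage $Z_0$ of $V(g_0)$ has simple normal crossings relative to $W$.*

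*Let $f\in\mathcal O(X)$ divide a power of $g_0$. Let $R$ be the completed local ring of $X$ at a closed point of characteristic $p$, and let $Y=Y_0\times_X\operatorname{Spec}R$. For rational $t\ge0$ put $\mathcal L=\mathcal O(\lfloor t\operatorname{div}f\rfloor)$ on $Y_0$ and $Y$. Then for every $B$,*
$$\ker\big(f^t:H^{n+1}_{\mathfrak m}(R)\to\mathbb E\big)=\ker\big(H^{n+1}_{\mathfrak m}(R)\to H^{n+1}_{\mathfrak m}R\Gamma(Y,\mathcal L)\big).$$

*Proof.* We use this $Y$ in Section 2.3, with $A$ the completed local ring of $\mathbb A^n_W$ and $g$ equal to $p$ times a power of $g_0$. Sections of $\mathcal L$ give sections of $\mathcal F_{0,t}$. So multiplication by $f^t$ factors as
$$H^{n+1}_{\mathfrak m}(R)\to H^{n+1}_{\mathfrak m}R\Gamma(Y,\mathcal L)\to E_{0,t}\xrightarrow{\ \iota\ }\mathbb E.$$
It suffices to show that the composite of the last two maps is injective. This can be tested on $p$-torsion. So let $\eta\in H^n_{\mathfrak m}R\Gamma(Y,\mathcal L/p)$ map to zero in $\mathbb E[p]$. We show that $\eta=0$.

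Let $C$ be the colimit of the cohomology complexes of $\mathcal F_{0,t}/p$ on the covers $\mathcal Y\otimes\mathbb O_m$. Let $\mathcal H^j$ be the colimit of the corresponding sheaves $R^j\nu_*$. In this proof, "almost zero" means killed by $p^\delta\in\mathbb O$ for all $\delta>0$. By Proposition 4.1, the image of $\eta$ in $H^n_{\mathfrak m}(C)$ is almost zero. Put $\varpi=\zeta_p-1$.

*Step 1: the sheaves $\mathcal H^j$.* Locally on $Y_0$, choose étale coordinates $T_1,\dots,T_n$ over $W$, with $Z_0=V(T_1\cdots T_l)$ and the other $T_i$ units. Then $f$ is a unit times $T^\mu$. Let $\operatorname{Spec}S$ be the corresponding open subset of $Y$.

The $T_i$ form a $p$-basis of $S/p$, so $S_\infty=(S\otimes_{\mathbb Z_p}\mathbb O)[T^{1/\infty}]$ has perfectoid completion. By (Q4), the sections of $\mathcal H^j$ over $S$ are almost
$$H^j\big(\widehat{\mathbb Z}(1)^n,\ T^{-t\mu}S_\infty/p\big).$$
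Decompose this by monomials $T^\beta$, as in Step 3 of Lemma 3.3. Summands with non-integral $\beta$ have cohomology killed by $\varpi$. The single integral summand is $\mathcal L(S)\otimes\mathbb O/p$. Its cohomology is its tensor product with the exterior algebra on the Kummer classes $\kappa(T_i)$. This gives two facts.

(i) The map $\mathcal L/p\otimes_{\mathbb F_p}\mathbb O/p\to\mathcal H^0$ is almost injective, and its cokernel is almost killed by $\varpi$.

(ii) Sending $d\log T_i$ to $\kappa(T_i)$ gives an almost isomorphism
$$\big(\Omega^j(\log Z_0)\otimes\mathcal L/p\big)\otimes_{\mathbb F_p}(\varpi\mathbb O/p\mathbb O)\ \simeq\ \varpi\mathcal H^j.$$

We must check that (ii) is independent of the coordinates. On a coordinate patch of $Y_0$, the same decomposition shows that $H^1(\widehat{\mathcal O}^+)$ is almost the sum of a free module on the $\kappa(T_i)$ and a module killed by $\varpi$. For a unit $v$, the identity
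$$\kappa(v)=\sum_i\frac{T_i\,\partial_iv}{v}\,\kappa(T_i)$$
holds after inverting $p$ and removing $Z_0$ [S3, Lemma 3.24]. These operations are injective on the free part. So the identity almost holds after multiplication by $\varpi$. Pulling it back to $Y$ shows that the local maps in (ii) glue.

*Step 2: vanishing.* Hara's theorem [Ha, Corollary 3.8] states the following. Let $V$ be smooth of dimension $n<p$ over $k$ and projective over an affine scheme. Let $Z$ be a simple normal crossings divisor such that $(V,Z)$ lifts to $W_2(k)$. If $\Theta$ is an ample $\mathbb Q$-divisor with fractional part supported in $Z$, then
$$H^i\big(V,\Omega^j(\log Z)(-Z-\lfloor-\Theta\rfloor)\big)=0\qquad(i+j>n).$$

Apply this to the special fibre of $Y_0$ with $\Theta=-t\operatorname{div}f-\epsilon G_0$. Here $G_0$ is the effective anti-ample divisor of the blow-up, and $\epsilon>0$ is so small that $\lfloor-\Theta\rfloor=\lfloor t\operatorname{div}f\rfloor$. Grothendieck and local duality give
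$$H^i_{\mathfrak m}R\Gamma\big(Y,\Omega^j(\log Z_0)\otimes\mathcal L/p\big)=0\qquad(i+j<n).$$
By (ii), $H^i_{\mathfrak m}R\Gamma(Y,\mathcal H^j)$ is therefore almost killed by $\varpi$ for $i+j<n$.

*Step 3: conclusion.* Consider the spectral sequence $H^i_{\mathfrak m}R\Gamma(Y,\mathcal H^j)\Rightarrow H^{i+j}_{\mathfrak m}(C)$. The differentials into the term $(n,0)$ come from the terms $(n-1-j,j)$ with $1\le j\le n-1$. By Step 2 and (i), the kernel of
$$H^n_{\mathfrak m}R\Gamma(Y,\mathcal L/p)\otimes_{\mathbb F_p}\mathbb O/p\to H^n_{\mathfrak m}(C)$$
is almost killed by $\varpi^n$. Hence $\eta\otimes p^\delta\varpi^n=0$ for every $\delta>0$. The valuation of $\varpi^n$ is $n/(p-1)<1$, so $p^\delta\varpi^n\ne0$ in $\mathbb O/p$ for small $\delta$. Thus $\eta=0$. ∎

**Proof of Theorem B.** Passing to a finite affine cover, assume that $K_X\ge0$ and $m(K_X+\Delta)=\operatorname{div}h$. Choose a Noether normalization $X_{\mathbb Q}\to\mathbb A^n_{\mathbb Q}$. Choose a nonzero polynomial $g_0$, divisible by $fh$, outside whose zero locus this map is étale. Choose a log resolution of $(X_{\mathbb Q},V(g_0))$ that is a blow-up with centre supported in $V(g_0)$.

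After spreading out, these data satisfy the hypotheses of Theorem 6.1 over $\mathbb Z_p$ for all but finitely many $p$. The excluded primes do not depend on $t$.

For $t=i/j$ we have
$$K_X+\Delta+t\operatorname{div}f=\tfrac1{mj}\operatorname{div}(h^jf^{mi}),$$
and $h^jf^{mi}$ divides a power of $g_0$. Apply Theorem 6.1 to this element with exponent $1/(mj)$. By formula (1), the annihilator in $\omega_R$ of the left-hand kernel is $\tau_B$. By duality, the annihilator of the right-hand kernel is $H^0(Y,\omega_Y\otimes\mathcal L^{-1})$, which is the multiplier ideal. ∎

**Proof of Corollary C.** The ideals $\mathcal J(f^t)$ take finitely many values for $0\le t\le1$. So for large $p$, each is trivial at $(p,x)$ exactly when it is trivial at the origin of $\mathbb A^n_{\mathbb Q}$. Theorem B with $B=\widehat{R^+}$ gives $\operatorname{ppt}(f)=\operatorname{lct}_0(f)$. Finally, $\mathbb Z_p[[x]]/(f)$ is perfectoid pure if and only if $\operatorname{ppt}(f)=1$ [BJPRSS, Proposition 2.8]. ∎

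**Example.** Let $f\in W[x_1,\dots,x_n]$ be a form of degree $d$ whose reduction defines a smooth projective hypersurface, and let $p>n+1$. Theorem 6.1 applies with $g_0=f$ and the blow-up of $x=0$. It gives $\operatorname{ppt}(f)=\min\{1,n/d\}$ for every $d$, including multiples of $p$.
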